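# Mobility Edge and Transfer Time of the QREM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study rigorously the population transfer (PT) protocol on the Quantum Random Energy Model with $n\to\infty$ spins. For a typical seed of energy density $\epsilon>0$, we determine the exact mobility edge and the exact exponent $\theta$ of the time $e^{\theta n}$ at which transfer sets in. We prove that the wavefunction stays in the target energy shell at all times and at every fixed transverse field, so there is no ergodic phase at finite energy density. In the extended phase the black-box gain over random search has exponent $\epsilon^2$. Since $\theta>\epsilon^2$, PT run to completion is exponentially slower than random search. We also prove, at finite $n$, that no time-independent driver chosen without knowledge of the instance gives a superpolynomial speedup for energy matching, whatever its strength or the evolution time. This decides among the three scenarios left open by Parolini and Mossi.

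## I. Introduction

Coherent tunnelling can connect distant minima of a rough energy landscape, and population transfer (PT) [2,3] is a proposal to use it as an algorithm. The user knows one string $z_0\in\{0,1\}^n$ of atypical energy $E$, called the seed, and wants others of about the same energy. Let $U=\sum_zE_z|z\rangle\langle z|$ be the cost function and $A=\sum_i\sigma_i^x$. The protocol has three steps.

1. Initialize the register in $|z_0\rangle$.
2. Evolve it with $H=U-\Gamma A$ for a time $t$, producing $\psi(t)$.
3. Read out all the spins in the $\sigma^z$ basis.

The run solves the *energy matching* problem if the outcome lies in
$$\Omega=\{z\ne z_0:\ |E_z-E|\le\Delta\}.$$
The success probabilities of PT and of one random guess, and the return probability, are
$$P_{\rm qu}(t)=\sum_{z\in\Omega}|\psi_z(t)|^2,\qquad P_{\rm cl}=2^{-n}|\Omega|,\qquad R(t)=|\psi_{z_0}(t)|^2 .$$

Parolini and Mossi [1] simulated this protocol on the Random Energy Model for $n\le20$, with a relative tolerance that corresponds to $\Delta\propto\sqrt n$. They found a growing gain $G=P_{\rm qu}/P_{\rm cl}$, but could not tell whether it outweighs the running time. They left three possibilities: no asymptotic advantage at any energy, an advantage in some range of energies, or an advantage hidden by finite-size effects. We prove that the first is correct, and we obtain the asymptotic gain and time exponents exactly.

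In Section II we recall the model and the competing predictions for its phase diagram. In Section III we state the main theorem and establish the mobility edge and the transfer time. In Section IV we show that the amplitude does not spill out of the shell. In Section V we compare PT with random search and extend the absence of a speedup to arbitrary drivers. Section VI lists what remains open. The appendices contain three resolvent estimates.

## II. The QREM and its phase diagram

In the Random Energy Model [4] the $E_z$ are independent, with density $p(v)=e^{-v^2/n}/\sqrt{\pi n}$. Its quantum version $H$ (the QREM) is an Anderson model on the hypercube. By symmetry we take $\epsilon=E/n>0$.

The predictions for its dynamics disagree. The forward scattering approximation [5,8] places the mobility edge at $\Gamma\approx\epsilon$ for small $\epsilon$, and in general at $m-1-\log m=\epsilon^2$, where $m=\epsilon/\Gamma$. Baldwin and Laumann [3] use related perturbation theory and numerics to predict trapped, tunnelling and excited phases. As noted in [1], their rates suggest no speedup over random search. Refs. [1,8] report an ergodic regime at finite $\epsilon$.

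Faoro, Feigel'man and Ioffe [6] instead neglect the effect of disorder on tunnelling and map the problem to the Rosenzweig–Porter model. They predict the edge $2\epsilon^2+I(m)=\log2$, the time exponent $\epsilon^2+I(m)$, and no ergodic phase at finite $\epsilon$, where
$$I(m)=\tfrac{1+m}2\log(1+m)+\tfrac{1-m}2\log(1-m).$$
Smelyanskiy et al. [7] reach the same edge diagrammatically. They also argue that nearby resonances dominate in part of the extended phase. These two works are the closest to ours, and the formula for the edge is theirs. Neither contains a proof.

On the rigorous side, Manai and Warzel described the eigenvectors near the ground state [9] and bounded eigenfunctions for $\epsilon>\Gamma$ [10]. They note that the latter bounds stop short of localization, and they quote $\epsilon=\Gamma$ as the expected threshold. Mobility edges have been proved on tree-like graphs (see [11]). We know of no earlier proof of the edge, of resonant delocalization, or of the transfer time in the QREM.

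We borrow spectral averaging [12], fractional moments [13], exponential weights [14], and the separation of sparse extreme energies used in [9]. The tunnelling amplitude and the counting of resonances come from Aizenman and Warzel [15]. Lower bounds by subharmonicity go back to Herman [16]. The main new step combines these last two ideas through a stopping argument in the complex energy plane.

## III. Quench dynamics at finite energy density

We proceed in four steps. 1) We define the exponents and state the theorem. 2) We express the return probability through the resolvent. 3) We prove that the seed is trapped before the transfer time. 4) We prove that it decays afterwards.

### Exponents and main theorem

For $x\in[0,1]$ and $\xi\in\mathbb C$, set
$$h(x)=-x\log x-(1-x)\log(1-x),\qquad b(x)=2\sqrt{x(1-x)},$$
$$\vartheta_\xi(x)=\operatorname{Re}\operatorname{arccosh}\frac{\xi}{\Gamma b(x)}\ge0,\qquad w_\xi(x)=2\int_0^{\min(x,1/2)}\vartheta_\xi(x')\,dx' .$$
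Thus $\xi$ lies on the ellipse with semi-axes $\Gamma b\cosh\vartheta_\xi$ and $\Gamma b\sinh\vartheta_\xi$, and $\vartheta_\xi=0$ for $\xi\in[-\Gamma b,\Gamma b]$. We write $w=w_\epsilon$.

On $(0,\frac12)$ we have $h'=2\operatorname{arccosh}(1/b)$. Hence $h-w\le0$ if $m\ge1$. If $m<1$, then $h-w$ increases strictly to its maximum at $x=\frac12$. In that case $w(\frac12)=I(m)$, because both sides vanish at $m=0$ and have $m$-derivative $\operatorname{artanh}m$.

Define $\Gamma_c(\epsilon)>\epsilon$ by
$$2\epsilon^2+I(\epsilon/\Gamma_c)=\log2, \tag{1}$$
with $\Gamma_c=\infty$ if $2\epsilon^2\ge\log2$. Then $\Gamma<\Gamma_c$ is equivalent to $\max(h-w)<2\epsilon^2$. For $\Gamma>\Gamma_c$ there is a unique $x_c\in(0,\frac12)$ with $h(x_c)-w(x_c)=2\epsilon^2$, and we put
$$\theta=\epsilon^2+w(x_c)=h(x_c)-\epsilon^2,\qquad q=\sqrt{w'(x_c)/h'(x_c)}<1. \tag{2}$$

The function $w$ is constant beyond $x_*=(1-\sqrt{1-m^2})/2$. Therefore
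$$\theta=\epsilon^2+I(m)\ \text{ and }\ q=0\qquad\text{if}\qquad 2\epsilon^2\ge\log2-I(m)-I(\sqrt{1-m^2}). \tag{3}$$
The function $I(\sqrt u)$ is convex in $u$, so the last expression is at most $\log 2-2I(2^{-1/2})<0.14$. Thus (3) covers the whole extended phase for $\epsilon\ge0.265$, including the line $\epsilon=0.27$ studied in [1]. Where its condition fails, $\theta$ is strictly smaller than the value predicted in [6].

Let $\bar R(T)=T^{-1}\int_0^\infty e^{-t/T}R(t)\,dt$.

**Theorem 1.** *Fix $\Gamma>0$ and a compact interval $J\subset(0,\sqrt{\log2})$ of any positive length. Draw $\epsilon$ uniformly from $J$ and condition the REM on $E_{z_0}=\epsilon n$. Let $\Delta\to\infty$ with $\Delta=o(n)$. As $n\to\infty$:*

*(a) $\sup_{t\ge0}|P_{\rm qu}(t)+R(t)-1|\to0$ in probability.*

*(b) If $\Gamma<\Gamma_c$ on $J$, then $\inf_{t\ge0}R(t)\to1$ in probability.*

*(c) If $\Gamma>\Gamma_c$ on $J$ and $0<\alpha<\min_J\theta$, then $\inf_{0\le t\le e^{\alpha n}}R(t)\to1$ in probability.*

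*(d) If $\Gamma>\Gamma_c$ on $J$, $\alpha>\max_J\theta$ and $T_n\ge e^{\alpha n}$, then $\limsup\mathbb E\bar R(T_n)\le\max_Jq<1$.*

In the region (3), the time-averaged success probability therefore jumps from 0 to 1 at the time $e^{\theta n}$.

### From the resolvent to the return probability

We take $z_0=0$ and write $|z|$ for the Hamming weight. Conjugating by $\prod_i\sigma_i^z$, we may assume $H=U+\Gamma A$. With probability at least $1-(2/e)^n$ all $|E_z|\le n$. Except in Section V, we therefore condition $p$ on $[-n,n]$. On that interval $e^{-v^2/n}/\sqrt{\pi n}\le p(v)\le e^{-v^2/n}$. "With high probability" (w.h.p.) means with probability $1-o(1)$.

For $\zeta=\lambda+i\eta$ with $\eta>0$, let
$$\mathcal G=(\zeta-H)^{-1},\qquad g_z=\mathcal G|z\rangle/\mathcal G_{zz},\qquad N_z(\zeta)=\|g_z\|^2\ge1.$$
The vector $g_z$ equals 1 at $z$ and solves $(\zeta-H)g_z=0$ elsewhere, so it does not depend on $E_z$. We may thus study $N_0$ in the model where all energies are i.i.d. We also have $\operatorname{Im}\mathcal G_{zz}^{-1}=\eta N_z$.

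By the spectral theorem for $H$ with the site $z$ deleted, $N_z=1+\int|\zeta-\lambda'|^{-2}\nu(d\lambda')$ for a positive measure $\nu$. Every function $N$ of this form satisfies
$$N(\zeta')\ge N(\zeta)\big(1+|\zeta'-\zeta|/\operatorname{Im}\zeta\big)^{-2}. \tag{4}$$

Let $\mu^v_z$ be the spectral measure of $|z\rangle$ when $E_z=v$. Spectral averaging [12] is the identity
$$\int_{\mathbb R}dv\,\mu_z^v(d\lambda)=d\lambda , \tag{5}$$
valid for a diagonal entry of any Hermitian matrix.

Let $\mu$ be the spectral measure of the seed, and sample $\lambda$ from it. Given the other energies, (5) shows that $\lambda$ has density at most $1/(n|J|)$. Moreover $\lambda\in nJ$ w.h.p., since $\int(\lambda-E)^2d\mu=\Gamma^2n$. This proves the following fact.

**(S)** *Up to $o(1)$ in total variation, a sample from $\mu$ is uniform on $nJ$ and independent of $(E_z)_{z\neq0}$.*

### Trapping of the seed

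Fix $\epsilon$ and a small $\delta>0$. Call $z$ a *well* if $E_z>(\epsilon-2\delta)n$. The set $W$ of wells has density $\rho\le\bar\rho:=e^{-(\epsilon-2\delta)^2n}$.

Replace the energy of each well by an independent sample of $p$ conditioned on $v\le(\epsilon-2\delta)n$. The resulting potential $U'$ is i.i.d., and it is independent of $W$ and of the original energies of the wells. Write
$$H'=U'+\Gamma A,\qquad \mathcal G'=(\zeta-H')^{-1},\qquad r=(\zeta-U')^{-1},\qquad Y=U-U',$$
and $W_0=W\cup\{0\}$. The symbol $o_\delta$ denotes a constant that tends to zero with $\delta$.

**Lemma 2.** *There is a deterministic set $\Lambda_n\subset n[\epsilon-\delta,\epsilon+\delta]$, whose complement in this interval has measure $o(n)$, with the following property. For each $\lambda_0\in\Lambda_n$, w.h.p. uniformly in $\lambda_0$, all complex $\zeta$ with $|\zeta-\lambda_0|\le2/n$ satisfy:*

*(i) $\|\mathcal G'\|\le\sqrt n$;*

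*(ii) $\sum_{z':\,\operatorname{dist}(z',z)\ge k}|\mathcal G'_{z'z}|^2\le e^{-n(w(k/n)-o_\delta)}$ for all $z$ and $0\le k\le n$;*

*(iii) $\|(\mathcal G'-r)1_{W_0}\|=O(n^{-3/2})$ and $\|1_{W_0}(\mathcal G'-r)1_{W_0}\|=O(n^{-2})$.*

The proof is in Appendix B. We now put the wells back.

**Proposition 3.** *Let $x\in[0,1]$ satisfy $\max_{[0,x]}(h-w)<2\epsilon^2$, and let $0<\alpha<\epsilon^2+w(x)$. For small $\delta$, let $\lambda$ be uniform on $n[\epsilon-\delta,\epsilon+\delta]$ and independent of the disorder. Then $N_0(\lambda+i\eta_n)\to1$ in probability whenever $e^{-\alpha n}\le\eta_n\le1/(2n)$. If $x=1$, any sequence $0<\eta_n\le1/(2n)$ is allowed.*

*Proof.* Up to $o(1)$ in total variation, $\lambda=\lambda_0+\lambda_1$ with $\lambda_0$ uniform on $\Lambda_n$ and $\lambda_1$ uniform on $[-\frac1{2n},\frac1{2n}]$. Condition on $\lambda_0$ and on a $U'$ satisfying (i) and (ii). Let $\mathbb E'$ be the remaining average. For any matrix $T$ and holomorphic vector function $f$, Cauchy's formula gives
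$$\|Tf(\zeta)\|^2\le4\operatorname*{Avg}_{|\zeta'-\lambda_0|=2/n}\|Tf(\zeta')\|^2. \tag{6}$$
In particular, (ii) holds up to a factor 4 for $\hat{\mathcal G}_{z'z}=\sup_{\lambda_1}|\mathcal G'_{z'z}|$.

For $S\subset W$ put $Y_S=Y1_S$ and $H_S=H'+Y_S$. Define on $\ell^2(S)$, and extend by zero,
$$T_S=(Y_S^{-1}-1_S\mathcal G'1_S)^{-1}=Y_S+Y_S(\zeta-H_S)^{-1}Y_S. \tag{7}$$
For $z'\in S$, the Schur formula reads
$$T_S|z'\rangle=(Y_{z'}^{-1}-\beta_{z'})^{-1}\big(|z'\rangle+T_{S\setminus z'}\mathcal G'|z'\rangle\big),$$
where $\beta_{z'}$ depends only on $\mathcal G'$ and $Y_{S\setminus z'}$.

For $z\notin S$ let $X(z,S)=\|T_S\mathcal G'|z\rangle\|$. Let $f_z$ be the part of $\mathcal G'|z\rangle$ at distance greater than $xn$ from $z$. Then
$$X(z,S)\le\|T_Sf_z\|+\sum_{z'\in S,\ \operatorname{dist}(z',z)\le xn}\frac{\hat{\mathcal G}_{z'z}}{|Y_{z'}^{-1}-\beta_{z'}|}\big(1+X(z',S\setminus z')\big). \tag{8}$$
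We use this for $S=W\setminus F$, where $F$ is a deterministic set containing $z$.

*Long hops.* For a fixed vector $f$, we have $\int d\lambda\,\|(\lambda+i\eta-H_S)^{-1}f\|^2=\pi\|f\|^2/\eta$. Also $\|Y\|\le2n$ and $\mathbb E'\|1_Wf\|^2=\rho\|f\|^2$. With (6), (7) and (ii), these give
$$\mathbb E'\|T_Sf_z\|^2\le B:=Cn^5\eta^{-1}e^{-n(\epsilon^2+w(x)-o_\delta)}.$$
If $x=1$ then $f_z=0$, and we set $B=0$.

*Short hops.* For $0<s<1$ and any $\beta\in\mathbb C$,
$$\mathbb E'\big[1_{z'\in W}|Y_{z'}^{-1}-\beta|^{-s}\big]\le\bar\rho\int_0^{2n}|Y^{-1}-\beta|^{-s}dY\le C_sn^2\bar\rho .$$
For the last step, substitute $u=1/Y$ on the set where the integrand exceeds 1. Hölder's inequality on each sphere around $z$, together with (ii), gives
$$C_sn^2\bar\rho\sum_{\operatorname{dist}(z',z)\le xn}\hat{\mathcal G}_{z'z}^s\le\kappa:=C_s'n^3\exp n\Big\{\max_{[0,x]}\big[(1-\tfrac s2)h-\tfrac s2w\big]-\epsilon^2+o_\delta\Big\}.$$
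Choose $s$ close to 1 and then $\delta$ small. Both $B$ and $\kappa$ are then exponentially small.

Let $\mathfrak m=\max_{F,\,z\in F}\mathbb E'X(z,W\setminus F)^s$, which is finite because $\eta>0$. Neither $\beta_{z'}$ nor $X(z',S\setminus z')$ depends on whether $z'$ is a well, or on its energy. Raising (8) to the power $s$ and averaging therefore gives
$$\mathfrak m\le B^{s/2}+\kappa(1+\mathfrak m).$$
Hence $X(0,W\setminus0)$ is exponentially small w.h.p.

Finally, $g_0$ is proportional to $\mathcal G'\big(|0\rangle+T_{W\setminus0}\mathcal G'|0\rangle\big)$. By (i) and (iii), this vector is $r_0|0\rangle+O(n^{-3/2})$, where $|r_0|\ge1/(3n)$. So $N_0\to1$. ∎

*Proof of Theorem 1(b,c).* Apply Proposition 3 with $x=1$ for (b), and with $x$ slightly below $x_c$ and $\eta=e^{-\alpha n}$ for (c). Finitely many of its windows cover $J$.

Let $\lambda_1,\lambda_2,\lambda_3$ be independent samples from $\mu$, and put $\zeta=\lambda_1+i\eta$. By (S), $N_0(\zeta)\to1$ in probability. Now $N_0-1$ is the variance of $(\zeta-\lambda')^{-1}$ under $\mu(d\lambda')$, divided by the squared modulus of its mean. Chebyshev's inequality gives $(\zeta-\lambda_3)/(\zeta-\lambda_2)\to1$. Thus, w.h.p.,
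$$|\lambda_2-\lambda_3|\le o(1)\,(|\lambda_1-\lambda_2|+\eta).$$
The same holds for each permutation of the samples, so
$$\max_{i,j}|\lambda_i-\lambda_j|/\eta\to0\quad\text{in probability}. \tag{9}$$

For all $t\le1/\eta$ we have $1-R(t)\le\iint\min\{2,(\lambda-\lambda')^2/\eta^2\}\,d\mu\,d\mu$. This proves (c). In case (b) the sequence $\eta_n$ is arbitrary. Choose it so small that $\mathbb E\inf_{t\le1/\eta_n}R$ is within $1/n$ of $\mathbb E\inf_tR$. ∎

### Decay of the seed

Let $|z|\ge2$. Let $u_0$ and $u_z$ solve $(\zeta-H)u=0$ off $\{0,z\}$, with values $(1,0)$ and $(0,1)$ at these two sites. Define
$$\tau=\Gamma(Au_0)(z),\qquad\sigma=\Gamma(Au_z)(z),\qquad M=\max(\|u_0\|^2,\|u_z\|^2).$$
None of these depends on $E_0$ or $E_z$. The function $M$ obeys (4), and $\operatorname{Im}(\zeta-\sigma)=\eta\|u_z\|^2$.

If $\hat H$ is $H$ with both sites deleted, the tunnelling amplitude is $\tau=\Gamma^2\langle z|A(\zeta-\hat H)^{-1}A|0\rangle$. It is holomorphic in $\zeta$, and $|\tau|\le\Gamma^2n/\eta$.

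Far from the real axis we can compute $\tau$. Put $\Phi_x(\xi)=-\frac12[h(x)+w_\xi(x)]$, a continuous function of $\xi\in\mathbb C$.

**Lemma 4.** *Let $0<x<\frac12$, and let $z$ be independent of the disorder with $\big||z|-xn\big|\le n^{2/3}$. For each $y>0$,*
$$n^{-1}\,\mathbb E\log|\tau(n(\epsilon'+iy))|\to\Phi_x(\epsilon'+iy)\quad\text{in }L^1([0,1],d\epsilon').$$

The proof is in Appendix C. Near the real axis, normalization forces $\tau$ to be small unless $M$ is large.

**Lemma 5.** *Fix $\zeta$ and $z$, with $|z|=k\ge2$. Let $M_*\ge1$ and $\tau_*>0$ satisfy $d_*:=\max(\eta M_*,\tau_*)\le1$. Let $p_*$ be the minimum of $p$ on $[\lambda-2\sqrt n,\lambda+2\sqrt n]$. Then*
$$\mathbb P\big(|\tau|\ge\tau_*,\ M\le M_*,\ |\sigma|\le\sqrt n\big)\le\frac{5M_*^2\max(\eta,\tau_*)}{\binom nkp_*\tau_*^2}.$$

*Proof.* Since $\sum_z|g_0(z)|^2/N_0=1$, permutation symmetry gives
$$\mathbb E\big[|g_0(z)|^2/N_0\big]\le\tbinom nk^{-1}. \tag{10}$$
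We have $g_0=u_0+cu_z$ with $c=\tau/(\zeta-E_z-\sigma)$. The event in the statement is independent of $E_z$. Given that event, $|\lambda-\operatorname{Re}\sigma-E_z|\le d_*$ with probability at least $2d_*p_*$. When this happens, $|c|\ge\tau_*/(2d_*)$ and
$$\frac{|g_0(z)|^2}{N_0}\ge\frac{|c|^2}{M_*(1+|c|)^2}\ge\frac{\tau_*^2}{9d_*^2M_*}.$$
Inserting this in (10) gives the claim. ∎

Because $\log|\tau|$ is subharmonic, the two lemmas are compatible only if $M$ becomes large.

**Proposition 6.** *Let $\Gamma>\Gamma_c(\epsilon)$ and $\alpha>\theta(\epsilon)$. Put $\pi_n(\epsilon')=\mathbb P\big(N_0(n\epsilon'+ie^{-\alpha n})\le n\big)$. Then*
$$\limsup_{a\to0}\ \limsup_{n\to\infty}\ \frac1{2a}\int_{\epsilon-a}^{\epsilon+a}\pi_n\le q(\epsilon).$$

*Proof.* Take $x\in(x_c,\frac12)$ and set
$$\ell=\tfrac12[w(x)-w(x_c)]\ge0,\qquad\gamma=\tfrac12[h(x)-w(x)]-\epsilon^2>0.$$
Choose $x$ so close to $x_c$ that $\alpha-\epsilon^2-w(x)>2\gamma$. Let $z$ have independent Bernoulli$(x)$ bits, conditioned on the high-probability event $\big||z|-xn\big|\le n^{2/3}$.

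Fix a small $\delta>0$ and numbers $\theta-\delta=\alpha_0<\dots<\alpha_L=\alpha$ with steps at most $\delta$. Put $\eta_j=e^{-\alpha_jn}$. Start an independent planar Brownian motion at a uniform point of $n([\epsilon-a,\epsilon+a]+iy)$. Let $\zeta_j$ be its first point on the line $\operatorname{Im}\zeta=\eta_j$.

In this proof, $o(1)$ refers to the successive limits $n\to\infty$, $y\to0$, $a\to0$. The horizontal increments of the $\zeta_j$ are Cauchy variables whose scale is the vertical drop. So each $\operatorname{Re}\zeta_j$ is uniform on $n[\epsilon-a,\epsilon+a]$ up to $o(1)$ in total variation.

With probability $1-o(1)$, the following three statements hold for all $j\le L$.

1. $|\zeta_{j'}-\zeta_j|\le n^{1/4}\eta_j$ for all $j'>j$.
2. If $N_0(\zeta_j)\le n$ and $N_z(\zeta_j)\le n$, then $M(\zeta_j)\le4n$. Moreover $M(\zeta_0)\le4n$.
3. If $M(\zeta_j)\le e^{3\delta n}$, then
$$n^{-1}\log|\tau(\zeta_j)|\le\Phi_x(\epsilon)+\max\big\{-\gamma,\ \tfrac12[\epsilon^2+w(x)-\alpha_j]\big\}+8\delta. \tag{11}$$

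Statement 1 is a Cauchy tail bound.

For statement 2, (10) and its translate show that, outside an event of probability $o(1)$, the hypothesis implies $|g_0(z)|,|g_z(0)|\le\frac12$. Then
$$u_0=\frac{g_0-g_0(z)g_z}{1-g_0(z)g_z(0)}$$
has norm at most $2\sqrt n$, and so does $u_z$. The hypothesis holds w.h.p. at $j=0$, by Proposition 3 and translation invariance.

For statement 3, note that $\sigma$ is the Stieltjes transform of a measure of mass $\Gamma^2n$. Kolmogorov's weak-type inequality gives $|\{\lambda:|\sigma(\lambda+i\eta)|>u\}|\le C\Gamma^2n/u$, uniformly in $\eta$. Hence $|\sigma(\zeta_j)|\le\sqrt n$ w.h.p. For small $a$ we also have $\binom nkp_*\ge\mathcal N:=e^{n(h(x)-\epsilon^2-\delta)}$. Apply Lemma 5 with
$$M_*=e^{3\delta n},\qquad \tau_*=e^{7\delta n}\max\big\{\mathcal N^{-1},(\eta_j/\mathcal N)^{1/2}\big\}.$$
For small $\delta$ we have $d_*\le1$, and the lemma bounds the probability by $5e^{-\delta n}$. The quantity $n^{-1}\log\tau_*$ is at most the right side of (11).

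*Stopping.* Let $j_*$ be the first $j$ with $M(\zeta_j)>n^2$, or $L$ if there is none. Assume statements 1–3. Then $j_*\ge1$, and (4) gives
$$M(\zeta_{j_*})\le n^2(1+n^{1/4}e^{\delta n})^2\le e^{3\delta n}.$$
So (11) applies at $j_*$. Its maximum is always at most $\ell+\delta/2$, and it equals $-\gamma$ if $j_*=L$.

If $j_*<L$, then (4) gives $M(\zeta_L)\ge n^2(1+n^{1/4})^{-2}>4n$. By statement 2, the event $\{N_0(\zeta_L)\le n,\ N_z(\zeta_L)\le n\}$ therefore forces $j_*=L$. Call its probability $\beta$.

The function $n^{-1}\log|\tau|$ is subharmonic on $\operatorname{Im}\zeta\ge\eta_L$ and is at most $\alpha+o(1)$ there. This upper bound also controls the event on which statements 1–3 fail. Lemma 4 at the starting point and optional stopping give
$$\Phi_x(\epsilon)-o(1)\le n^{-1}\mathbb E\log|\tau(\zeta_{j_*})|\le\Phi_x(\epsilon)+(1-\beta)\ell-\beta\gamma+9\delta+o(1).$$
Hence $\beta\le(\ell+9\delta)/(\ell+\gamma)+o(1)$.

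*From two sites to one.* Let $\mathcal L=\{z':N_{z'}(\zeta_L)\le n\}$, a random set whose law is translation invariant. Convolution with the Bernoulli$(x)$ product measure fixes constants and has eigenvalues $(1-2x)^k\ge0$. Therefore
$$\beta+o(1)\ge\mathbb E\,(2^{-n}|\mathcal L|)^2\ge\Big(\frac1{2a}\int_{\epsilon-a}^{\epsilon+a}\pi_n\Big)^2-o(1).$$
Now let $\delta\to0$ and then $x\downarrow x_c$. The claim follows from
$$\frac{\ell}{\ell+\gamma}=\frac{w(x)-w(x_c)}{h(x)-h(x_c)}\to q^2. \qquad∎$$

*Proof of Theorem 1(d).* With $\eta=1/T$,
$$\bar R(T)=\iint\frac{\eta^2\,\mu(d\lambda)\mu(d\lambda')}{\eta^2+(\lambda-\lambda')^2}=\int\eta^2|\mathcal G_{00}|^2N_0\,d\mu\le\int\frac{\mu(d\lambda)}{N_0(\lambda+i\eta)}.$$
The last step uses $|\mathcal G_{00}|^{-1}\ge\eta N_0$. The double integral is nonincreasing in $T$, so we may take $T=e^{\alpha n}$. By (S), $\mathbb E\bar R\le|J|^{-1}\int_J\pi_n+o(1)$. By Proposition 6 and Lebesgue's differentiation theorem, every weak-* limit point of $\pi_n$ in $L^\infty(J)$ is at most $q$ almost everywhere. ∎

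## IV. PT quality: absence of spillage

Decay of the seed is useful only if the amplitude lands in $\Omega$. We now show that it does.

*Proof of Theorem 1(a).* For any $\Gamma$, Proposition 3 applies with $x=0$, $0<\alpha<\min_J\epsilon^2$ and $\eta=e^{-\alpha n}$. So (9) holds. Sample $\lambda$ from $\mu$ and put $\phi(t)=1_{[\lambda-\eta,\lambda+\eta]}(H)\psi(t)$. Then w.h.p., for all $t$,
$$\|\psi(t)-\phi(t)\|=o(1),\qquad \|(\lambda-H)\phi(t)\|\le\eta.$$

Cover $J$ by finitely many windows of Lemma 2. By (S), w.h.p. the conclusions of that lemma hold at $\zeta=\lambda$ for one of them. We have $H=H'+Y$, where $Y$ is supported on $W_0$ and $\|Y\|\le2n$. Hence $\phi=\mathcal G'Y\phi+O(\sqrt n\,\eta)$. By (iii),
$$\|(1-1_{W_0})\phi\|=O(n^{-1/2}),\qquad 1_{W_0}\phi=rY\phi+O(1/n).$$
Multiplying the second relation by $\lambda-U'$ gives $\|(\lambda-U)1_{W_0}\phi\|=O(1)$, uniformly in $t$. Its component at the seed at $t=0$ shows that $|\lambda-E|=O(1)$. So $\phi(t)$ has weight $O(\Delta^{-2}+n^{-1})$ outside $\Omega\cup\{0\}$. ∎

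The size of $\Omega$ is a binomial variable, so $P_{\rm cl}=e^{-n(\epsilon^2+o(1))}$ w.h.p. By (a), the Shannon entropy of $|\psi_z(t)|^2$ is then at most $n(\log2-\epsilon^2)+o(n)$ at all times. In the notation of [1],
$$D_{\rm dyn}\le1-\epsilon^2/\log2<1\quad\text{for every fixed }\Gamma.$$
For typical seeds, the ergodic regime of [1,8] and the excited phase of [3] do not survive the limit $n\to\infty$.

## V. Quantum advantage

For $\Gamma>\Gamma_c$, let PT run beyond the transfer time. By Theorem 1(a,d), its time-averaged gain is $e^{n(\epsilon^2+o(1))}$ with probability bounded away from zero. That probability tends to one in the region (3). Since $P_{\rm qu}\le1$, the gain exponent $\alpha_g=\epsilon^2$ is the largest possible.

### Running time of the transverse-field protocol

As in [1], the comparison that accounts for time is $K=nG/t$. We measure completion of PT by the transferred probability, whereas [1] uses saturation of the entropy. The time exponent is then $\alpha_t=\theta$, and the exponent of $K$ is
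$$\alpha_g-\alpha_t=-w(x_c)<0.$$
At $\epsilon=0.27$, Eq. (1) gives $\Gamma_c\approx0.289$. At the point $\Gamma=0.4$ used in [1], Eq. (3) gives the following values.

| | Fit for $n\le20$ in [1] | Limit $n\to\infty$ |
|---|---|---|
| $\alpha_g$ | $0.09\pm0.04$ | $0.073$ |
| $\alpha_t$ | $0.04\pm0.02$ | $0.322$ |
| $\alpha_g-\alpha_t$ | $0.05\pm0.04$ | $-0.249$ |

Increasing $\Gamma$ lowers $w$, and hence lowers $x_c$. By (2), $\theta$ decreases strictly from $\log2-\epsilon^2$ at $\Gamma_c$ to $\epsilon^2$ as $\Gamma\to\infty$. The mobility edge, where the finite-size gain peaks in [1], is thus asymptotically the slowest point of the extended phase.

### Arbitrary drivers

One might still hope to win by stopping early, letting $\Gamma$ grow with $n$, or changing the driver. The next bound excludes all three. Here $p$ is the untruncated Gaussian, $\mathcal I=[E-\Delta,E+\Delta]$, and $\bar P_{\rm cl}=\int_{\mathcal I}p$.

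**Theorem 7.** *Let $n\ge4$, $\Delta>0$ and $\mathcal I\subset[-n,n]$. Evolve a unit vector with $U+H_D(t')$, where the Hermitian driver $H_D$ is piecewise constant on $[0,t]$ with $Q$ pieces. Suppose that the vector, the driver and $t$ are independent of $(E_z)_{z\ne z_0}$. Then*
$$\mathbb EP_{\rm qu}(t)\le\bar P_{\rm cl}\left(1+8n\sqrt{\frac{Qt}{\min(1,\Delta)}}\right)^2 .$$

*Proof.* We compare two evolutions as in the hybrid argument [17], and then apply spectral averaging.

Fix $z\neq z_0$, and let $\psi^v$ be the solution with $E_z$ replaced by $v$. Let $H_j^v$ be its Hamiltonian on the $j$th piece $[t_{j-1},t_j]$. Duhamel's formula gives
$$\|\psi^v(t)-\psi(t)\|\le|v-E_z|\sum_{j=1}^Q\big\|f_j(H^v_j)|z\rangle\big\|,\qquad f_j(\lambda)=\int_{t_{j-1}}^{t_j}e^{-i\lambda(t_j-t')}\psi_z(t')\,dt'.$$
The function $f_j$ does not depend on $v$. By (5) and Plancherel's theorem,
$$\int dv\,\big\|f_j(H_j^v)|z\rangle\big\|^2=\int|f_j|^2d\lambda=2\pi\int_{t_{j-1}}^{t_j}|\psi_z|^2dt'.$$
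Apply Cauchy–Schwarz in $j$ and sum over $z$, using $\|\psi\|=1$. This gives
$$\sum_{z\ne z_0}\int\frac{|\psi^v_z(t)-\psi_z(t)|^2}{(v-E_z)^2}\,dv\le2\pi Qt. \tag{12}$$

By independence, $\mathbb EP_{\rm qu}=\mathbb E\sum_{z\ne z_0}\int_{\mathcal I}p(v)|\psi_z^v(t)|^2dv$. Put $p_{\max}=\max_{\mathcal I}p$ and $E_{\max}=\max_{z\ne z_0}|E_z|$. Minkowski's inequality and (12) give
$$\sqrt{\mathbb EP_{\rm qu}}\le\sqrt{\bar P_{\rm cl}}+\sqrt{2\pi Qt\,p_{\max}\,\mathbb E(n+E_{\max})^2}.$$

The tail bound $\mathbb P(E_{\max}^2>u)\le2^ne^{-u/n}$ gives $\mathbb EE_{\max}^2\le n^2\log2+n\le n^2$. So the last expectation is at most $4n^2$. Finally, $|p'/p|\le2$ on $\mathcal I$, which gives $\bar P_{\rm cl}\ge\frac12(1-e^{-2})\min(1,\Delta)\,p_{\max}$. The claim follows since $16\pi/(1-e^{-2})<64$. ∎

For PT, $Q=1$. Consider any prearranged sequence of runs, and charge $1+t_i$ for a run of length $t_i$. By a union bound, the probability of at least one success is at most
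$$\frac{65\,n^2\bar P_{\rm cl}}{\min(1,\Delta)}\sum_i(1+t_i).$$
Whenever $\Delta\ge1/\mathrm{poly}(n)$, PT therefore costs at least as much as random search, up to a polynomial factor. This is the first scenario of [1].

The bound is consistent with the speedups discussed in [2,6], whose targets lie in exponentially narrow energy windows. It also shows that, for the wide shell, a piecewise constant protocol needs exponentially many switches to match Grover's algorithm.

## VI. Conclusions

We have proved that a typical seed of finite energy density has two dynamical phases, separated by the curve (1). For $\Gamma<\Gamma_c$ it is trapped forever. For $\Gamma>\Gamma_c$ it decays into its own energy shell at the time $e^{\theta n}$ given by (2). This establishes the edge predicted in [6,7] against the forward scattering prediction, and it corrects the time exponent of [6] outside the region (3). For energy matching, PT attains the largest possible black-box gain exponent but gives no superpolynomial speedup, and neither does any other instance-independent static driver.

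Several questions remain open.

1. Outside the region (3), we prove that a fraction at least $1-q>0$ of the probability is transferred. We expect the transfer to be complete there too.
2. Theorem 1 concerns typical seed energies and fixed $\Gamma$. It does not describe the transfer on the critical line, or seeds tuned into resonance with a level of the driver. Theorem 7 does cover these cases.
3. We bound the fractal dimension from above but do not determine it.
4. The proofs use the independence of the energies. They say nothing about correlated landscapes such as $k$-SAT, where PT may still be useful.

## Appendix A: Exponential weights in Hamming space

Let $\vartheta\ge0$ and $\varphi$ be continuous real functions on $[0,1]$, regarded also as diagonal operators through $x=|z|/n$. Put $F(k)=\sum_{j<k}\vartheta(j/n)$ and $A_\pm=e^{\pm F}Ae^{\mp F}$. Write $v_k$ for the restriction of a vector $v$ to the sphere $|z|=k$. We claim that, uniformly in $v$,
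$$\operatorname{Re}\langle e^{i\varphi}v,A_\pm v\rangle\le n\sum_k\Big[\big(b\,|\cosh(\vartheta-i\varphi)|\big)(k/n)+o(1)\Big]\|v_k\|^2. \tag{A1}$$

The spheres $k$ and $k+1$ form a biregular bipartite graph. Hence $c_k=\langle v_{k+1},Av_k\rangle$ satisfies
$$2|c_k|\le\sqrt{(k+1)(n-k)}\,\big(\|v_k\|^2+\|v_{k+1}\|^2\big).$$
In the terms coupling these two spheres, replace $\varphi((k+1)/n)$ by $\varphi(k/n)$. The total error is $o(n)\|v\|^2$. These terms then contribute
$$\operatorname{Re}\big[e^{\pm\vartheta-i\varphi}c_k+e^{\mp\vartheta-i\varphi}\bar c_k\big]=2\operatorname{Re}\big[\cosh(\pm\vartheta-i\varphi)c_k\big].$$
Summing over $k$ and using uniform continuity gives (A1).

Note that $|\cosh(\vartheta-i\varphi)|$ is the support function, in the direction $e^{i\varphi}$, of the ellipse with semi-axes $\cosh\vartheta$ and $\sinh\vartheta$.

## Appendix B: The resolvent without wells

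We prove Lemma 2. Constants may depend on $\epsilon$, $\delta$ and $\Gamma$. Part (i) is a rigorous form of the narrowness of the driver bands argued in [6,7].

We use the matrix Hoeffding inequality [18, Theorem 1.3]. Let $X_i$ be independent, centred, Hermitian matrices of size $D$, with $X_i^2\preceq A_i^2$ for fixed Hermitian $A_i$. Then
$$\mathbb P\Big(\big\|\textstyle\sum X_i\big\|\ge u\Big)\le2D\exp\Big(-\frac{u^2}{8\|\sum A_i^2\|}\Big).$$

Let $P$ be the spectral projection of $A$ onto $|A|>n^{2/3}$. Its diagonal is constant, and $P_{zz}\le2e^{-n^{1/3}/2}$. Take $A_z=P|z\rangle\langle z|P$, so that $\sum_zA_z^2=P_{00}P$. For any diagonal $\chi$ with i.i.d. entries in $[0,1]$, the inequality shows that w.h.p.
$$\|P(\chi-\mathbb E\chi)P\|\le n^{-10}. \tag{B1}$$

**Part (i).** First take $\zeta=\lambda_0$. The entries of $r$ lie in $[\frac1{2n},\frac1{\delta n}]$. Their variance is $O(n^{-3})$, since $|r_z-1/\lambda_0|\le C|U'_z|/n^2$. Let $\bar r=\mathbb Er_z$. Applying (B1) to $r$ and $(r-\bar r)^2$ gives
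$$PrP=\bar rP+O(n^{-10}),\qquad\|(1-P)rP\|=O(n^{-3/2}).$$

Put $B=\Gamma A(1-P)$, so that $\|B\|\le\Gamma n^{2/3}$. The operator
$$\mathcal G^\circ=(\lambda_0-U'-B)^{-1}=r+rB(1-rB)^{-1}r$$
has norm $O(1/n)$. The middle factor $B(1-rB)^{-1}$ begins and ends with $1-P$. Therefore
$$P\mathcal G^\circ P=\bar rP+O(n^{-7/3}).$$

Define $\Lambda_n$ by the condition $\operatorname{dist}(1/\bar r,\Gamma\mathbb Z)\ge n^{-1/4}$. The derivative of $1/\bar r$ in $\lambda_0$ is $\mathbb Er_z^2/\bar r^2\in[1,C]$. So the complement of $\Lambda_n$ has measure $O(n^{3/4})$.

The spectrum of $A$ consists of integers. For $\lambda_0\in\Lambda_n$, the singular values of $1-\bar r\Gamma A$ are thus at least $cn^{-5/4}$. Replacing $\bar r$ by $P\mathcal G^\circ P$ changes this operator by only $O(n^{-4/3})$ on the range of $P$. Hence
$$\mathcal G'=\mathcal G^\circ+\mathcal G^\circ\,\Gamma AP\,(1-P\mathcal G^\circ P\,\Gamma A)^{-1}P\mathcal G^\circ$$
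has norm $O(n^{1/4})$. This bound persists for $|\zeta-\lambda_0|\le2/n$.

**Part (ii).** Let $S=\{z:|U'_z|>n^{2/3}\}$, which has density $O(e^{-n^{1/3}})$. Applying (B1) to $1_S$ gives
$$\|A1_S\|\le n^{2/3}+n\|P1_S\|\le2n^{2/3}.$$
The rest of the argument is deterministic and works for every centre, so we take $z=0$.

Let $x_\delta$ be the largest $x\le\frac12$ with $\Gamma b(x)\le\epsilon-2\delta$. Use Appendix A with $\varphi=0$ and $\vartheta=\min(\vartheta_{\epsilon-2\delta},1/\delta)$. Then $\Gamma b\cosh\vartheta\le\epsilon-2\delta$ on $[0,x_\delta]$.

Let $1\le k\le nx_\delta$, and let $v$ be supported on the ball $|z'|<k$. Split $v$ into its parts on and off $S$. The terms of $\langle v,A_-v\rangle$ that involve $S$ are $O(n^{2/3})\|v\|^2$, because $0\le A_-\le e^{1/\delta}A$ entrywise. On $S$ we use $U'\le(\epsilon-2\delta)n$. Off $S$ we use $U'\le n^{2/3}$ and (A1). Together these give
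$$\operatorname{Re}\langle v,(\zeta-U'-\Gamma A_-)v\rangle\ge\tfrac12\delta n\|v\|^2. \tag{B2}$$

Let $f$ be a unit vector supported on $|z'|\ge k$. Put $u=\mathcal G'f$ and $v=e^{-F}1_{<k}u$. Since $(\zeta-H')u=0$ on the ball,
$$1_{<k}(\zeta-U'-\Gamma A_-)v=\Gamma e^{-F}1_{<k}A1_{\ge k}u.$$
The right side lives on the sphere $k-1$. By (B2) and (i), $|u(0)|\le\|v\|\le C\sqrt n\,e^{-F(k)}$. Taking the supremum over $f$, and using the symmetry of $\mathcal G'$, gives
$$\sum_{|z'|\ge k}|\mathcal G'_{z'0}|^2\le Cne^{-2F(k)}.$$

For $k>nx_\delta$, use that the left side decreases with $k$ and that $\vartheta=0$ on $(x_\delta,\frac12]$. The case $k=0$ follows from (i). Finally, $2\int_0^x\vartheta\to w(x)$ uniformly on $[0,\frac12]$ as $\delta\to0$. This proves (ii).

**Part (iii).** Since $\rho$ is exponentially small, a union bound shows that w.h.p. every ball of radius 10 contains at most $C$ points of $W_0$. The matrix $A^{2j}$ is positive semidefinite with diagonal $O(n^j)$, so all its entries are $O(n^j)$. For $j\le5$ it follows that
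$$\|A^j1_{W_0}\|^2=\|1_{W_0}A^{2j}1_{W_0}\|=O(n^j),\qquad\|1_{W_0}A1_{W_0}\|=O(1).$$
Entrywise domination then gives $\|(Ar)^j1_{W_0}\|=O(n^{-j/2})$. Both claims follow from (i) and the identity
$$\mathcal G'=r\sum_{j=0}^4(\Gamma Ar)^j+\mathcal G'(\Gamma Ar)^5. \qquad∎$$

## Appendix C: The tunnelling amplitude at complex energy

We prove Lemma 4. We first obtain an upper bound. We then show that it is attained, using that the leading term of $\tau$ at $\zeta=\infty$ does not depend on the disorder.

**Upper bound.** Fix $\xi$ with $\operatorname{Im}\xi>0$, and let $\zeta=n\xi$. As a function of $E_{z'}$, the entry $\mathcal G_{z'0}$ has the form $c_1/(c_2-E_{z'})$ with $\operatorname{Im}c_2\ge n\operatorname{Im}\xi$. Its modulus therefore varies by a factor of at most $1+2/\operatorname{Im}\xi$ over $E_{z'}\in[-n,n]$. Hence, for every $z'$,
$$\mathbb E\big[E_{z'}^2|\mathcal G_{z'0}|^2\big]\le C_\xi\, n\,\mathbb E|\mathcal G_{z'0}|^2. \tag{C1}$$

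Take $\vartheta=(1-\delta)\min(\vartheta_\xi,1/\delta)$. For every $x'\in[0,1]$, the point $\xi$ lies outside the filled ellipse with semi-axes $\Gamma b\cosh\vartheta$ and $\Gamma b\sinh\vartheta$. By compactness its distance from the ellipse is at least some $c>0$. Let $e^{i\varphi(x')}$ be the direction from the nearest point of the ellipse to $\xi$, which is continuous in $x'$. Then (A1) gives, for large $n$ and all $v$,
$$\|(\zeta-\Gamma A_+)v\|\ge\tfrac12cn\|v\|.$$

The vector $v=e^F\mathcal G|0\rangle$ satisfies $(\zeta-\Gamma A_+)v=|0\rangle+Uv$. By (C1),
$$\tfrac12cn\,(\mathbb E\|v\|^2)^{1/2}\le1+C\sqrt n\,(\mathbb E\|v\|^2)^{1/2}.$$
So $\mathbb E\|v\|^2\le1$ for large $n$. By permutation symmetry, $\mathbb E|\mathcal G_{z0}|^2\le\binom nk^{-1}e^{-2F(k)}$ for $|z|=k$.

The inverse of the $2\times2$ block of $\mathcal G$ on $\{0,z\}$ has entries $O(n)$, and its off-diagonal entry is $-\tau$. Thus $|\tau|\le Cn^2|\mathcal G_{z0}|$. Applying Jensen's inequality and letting $\delta\to0$ gives
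$$\limsup_n\,n^{-1}\mathbb E\log|\tau(n\xi)|\le\Phi_x(\xi). \tag{C2}$$
By complex conjugation, this holds for all non-real $\xi$.

**Equality.** Let $k=|z|$, $\Sigma=[-1-\Gamma,1+\Gamma]$, and
$$\Psi_n(\xi)=\mathbb E\Big[n^{-1}\log|\tau(n\xi)/\xi|-\Phi_{k/n}(\xi)\Big].$$
Outside $\Sigma$, the function $\tau(n\xi)$ is holomorphic and $\Phi_{k/n}$ is harmonic. So $\Psi_n$ is subharmonic there.

There are $k!$ shortest paths from $0$ to $z$. As $\zeta\to\infty$, this gives $\tau(\zeta)=k!\,\Gamma^k\zeta^{1-k}(1+O(1/\zeta))$. Integrating $\vartheta_\xi=\log(2|\xi|/\Gamma b)+O(|\xi|^{-2})$ gives
$$\Phi_x(\xi)=x\log\frac{x\Gamma}{e|\xi|}+O(|\xi|^{-2}).$$
Therefore $\Psi_n$ extends subharmonically to $\infty$, with
$$\Psi_n(\infty)=n^{-1}\mathbb E\log\big(n\,k!\,e^k/k^k\big)\ge0.$$

Let $\omega$ be the harmonic measure, seen from $\infty$, of the curve $\operatorname{dist}(\xi,\Sigma)=y$. On this curve $|\tau|\le\Gamma^2/y$, so $\Psi_n$ is bounded above uniformly in $n$. By (C2) and dominated convergence, $\int\Psi_n^+d\omega\to0$. Subharmonicity gives $\int\Psi_n\,d\omega\ge\Psi_n(\infty)\ge0$. Hence $\int|\Psi_n|\,d\omega\to0$.

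The segment $[0,1]+iy$ lies in the interior of a straight part of the curve, so the density of $\omega$ is bounded below on it. This proves the lemma. ∎
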